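# The Wiener criterion for parabolic equations with measurable coefficients and for Hörmander operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Evans–Gariepy form of Wiener's criterion is necessary and sufficient for boundary regularity whenever the fundamental solution has two-sided Gaussian bounds. The exponents in the two bounds need not agree. This covers divergence form equations with bounded measurable coefficients, evolutive Hörmander operators, and Kolmogorov operators. We also obtain a modulus of continuity at every regular point and a Petrovskii test for each operator. Finally, we find the optimal modulus, $1/\log\log(1/r)$, under which divergence form coefficients can be frozen at a boundary point without changing its regularity.

## 1. Introduction

Let $\mathcal H$ be an evolution operator with fundamental solution $\Gamma$. Let $\Omega$ be a bounded open subset of space-time, with complement $E$. A point $z_0\in\partial\Omega$ is *regular* if, for every $\varphi\in C(\partial\Omega)$, the Perron solution satisfies $H_\varphi(z)\to\varphi(z_0)$ as $z\to z_0$. Fix $\lambda>1$ and put
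$$g=\Gamma(z_0,\cdot),\qquad \mathbf B(a)=\{g\ge a\}\cup\{z_0\},\qquad E_k=\big(E\cap\{\lambda^k\le g\le\lambda^{k+1}\}\big)\cup\{z_0\}.$$
Write $\Gamma\mu(z)=\int\Gamma(z,w)\,d\mu(w)$. For compact $K$ let
$$\operatorname{cap}K=\sup\{\mu(K):\ \mu\ge0,\ \operatorname{supp}\mu\subset K,\ \Gamma\mu\le1\}.$$
The Wiener criterion is the statement
$$z_0\text{ is regular}\iff\sum_{k\ge1}\lambda^k\operatorname{cap}E_k=\infty. \tag{W}$$

### Previous results

For the heat equation, necessity is due to Lanconelli [L73] and sufficiency to Evans and Gariepy [EG]. The criterion has since been proved for:

- divergence form operators with smooth coefficients (Garofalo–Lanconelli [GL]) and with $C^1$-Dini coefficients (Fabes–Garofalo–Lanconelli [FGL]);
- the heat equation on the Heisenberg group (Garofalo–Segala [GS]) and on H-type groups (Rotz [R]);
- Kolmogorov operators with constant diffusion matrix (Garofalo [G], 2026).

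These proofs use an explicit formula or precise asymptotics for $\Gamma$. Under Gaussian bounds alone, two weaker kinds of result are known.

Tralli and Uguzzoni [TU] characterize regularity by a series of balayages over the thicker shells with levels $\lambda^{k\log k}$. The resulting necessary and sufficient capacitary conditions differ. They point out that (W) is not known even for $\sum X_j^2-\partial_t$.

Lanconelli [L75], Lanconelli–Tralli–Uguzzoni [LTU] and Jung–Kim–Lee [JKL] give tests built from Gaussian kernels. For measurable coefficients the sharpest is that of [JKL] (2026). Its sufficient condition uses the exponent of the lower Gaussian bound and its necessary condition uses the exponent of the upper bound, so a gap remains when these differ.

For the heat equation, Kim [K] recently proved a boundary estimate in terms of the series in (W).

### New results

We consider four classes of operators.

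**(I)** $\operatorname{div}(A(x,t)\nabla)-\partial_t$ in $\mathbb R^{N+1}$, with $A$ bounded, measurable and uniformly elliptic, not necessarily symmetric.

**(II)** $\sum a_{ij}(x,t)\partial_{ij}-\partial_t$, uniformly parabolic, with Dini mean oscillation in $x$ as in [JKL].

**(III)** The class of [TU, §1.1]. These are smooth hypoelliptic operators with Gaussian bounds relative to a doubling geodesic metric on $\mathbb R^N$. By [BBLU], the class contains, on bounded sets, all operators $\sum a_{ij}X_iX_j+\sum b_jX_j-\partial_t$ with Hörmander vector fields $X_j$, smooth coefficients, and $(a_{ij})$ symmetric and uniformly positive definite.

**(IV)** $\operatorname{div}(\sigma A(x,t)\sigma^T\nabla)+\langle Bx,\nabla\rangle-\partial_t$, where the constant matrices $(\sigma,B)$ satisfy Kalman's rank condition, and $A$ is smooth, symmetric, positive definite, and constant outside a compact set.

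**Theorem 1.** *For every operator in (I)–(IV), every bounded open $\Omega$ and every $z_0\in\partial\Omega$,*
$$z_0\text{ is regular}\iff\sum_{k\ge1}\lambda^k\operatorname{cap}E_k=\infty\iff\int_1^\infty\operatorname{cap}(E\cap\mathbf B(a))\,da=\infty .$$
*The boundary estimate (2.4) below holds. In cases (I) and (II), $\operatorname{cap}$ may be replaced by the classical thermal capacity.*

In (I) and (II), regularity thus depends on the operator only through the function $g$, up to bounded factors. Petrovskii's examples [P] show that it does depend on the operator.

The main consequence drawn in [GL] is that smooth coefficients may be frozen at $z_0$. We determine exactly how much continuity this requires.

**Theorem 2.** *Let $\omega$ be continuous and nondecreasing, with $\omega(0)=0$. Consider operators of class (I) for which there is a constant matrix $A_0$ with $|A-A_0|\le\omega(r)$ a.e. on $\{|x|<r,\ |t|<r^2\}$ for all small $r$.*

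*(a) If $\omega(r)\log\log(1/r)$ is bounded as $r\to0$, then, for every $\Omega$ with $0\in\partial\Omega$, the origin is regular for $A$ if and only if it is regular for $A_0$.*

*(b) Otherwise this conclusion fails for some such operator and some $\Omega$.*

### Method

We show that the events "the diffusion started at $z_0$ hits $E_k$" are almost uncorrelated. Deriving Wiener tests from correlation bounds is a classical idea; see Lamperti [Lam]. The difficulty is that Gaussian bounds do not determine $g$ up to a bounded factor, so the shape of the shells is unknown.

The new ingredient is Proposition 8, which says that the diffusion is unlikely to cross many level sets of $g$ quickly. It rests on the following observation. If $g$ drops by a factor $2$ at a small scale near $z$, then Hölder continuity forces $g$ to be much *larger* than $g(z)$ at later times on larger scales. This gain makes a sum over all scales converge.

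## 2. The general theorem

From now on we reverse time, so that the diffusion runs forward. Let $I=[T_1,T_2]$ with $T_1<0<T_2$, let $S=\mathcal X\times I$, and write $t(z)$ for the time coordinate of $z\in S$.

For each nondegenerate compact interval $J\subset I$ we are given a metric $d_J$ on $\mathcal X$, with open balls $B_J$ and compact closed balls $\bar B_J$. We are also given Radon measures $m_t$ on $\mathcal X\cong\mathcal X\times\{t\}$, measurable in $t$. Put $dm=dm_t\,dt$. The model case is $d_J=d/\sqrt{|J|}$ with $m_t$ Lebesgue measure. We assume the following for some $\Lambda\ge1$.

**(A1)** If $J\subset J'$ and $\theta=|J|/|J'|$, then
$$\Lambda^{-1}\theta^\Lambda d_J\le d_{J'}\le\Lambda\theta^{1/\Lambda}d_J .$$

**(A2)** For $s,t\in J$ and $R\ge1$, we have $0<m_t(B_J(x,2R))\le\Lambda m_s(B_J(x,R))$. The volumes $V_J(x)=m_{\min J}(B_J(x,1))$ satisfy $V_J(x)\le\Lambda\theta^{1/\Lambda}V_{J'}(x)$, with $J,J',\theta$ as in (A1).

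**(A3)** The kernel $\Gamma(z,w)$ vanishes for $t(w)\le t(z)$ and is continuous for $t(w)>t(z)$. For $z=(x,s)$, $w=(y,t)$, $s<u<t$ and $J=[s,t]$,
$$\int\Gamma(z,\cdot)\,dm_t=1,\qquad \Gamma(z,w)=\int\Gamma(z,\zeta)\Gamma(\zeta,w)\,dm_u(\zeta),$$
$$\frac{e^{-\Lambda d_J(x,y)^2}}{\Lambda V_J(x)}\le\Gamma(z,w)\le\frac{\Lambda e^{-d_J(x,y)^2/\Lambda}}{V_J(x)} .$$

Unless stated otherwise, $c$, $C$ and the constants in $\asymp$ are positive and depend only on $\Lambda$ and $\lambda$.

By (A1) all the $d_J$ define the same topology. Iterating the doubling condition gives, for $t\in J\subset J'$ and $\delta>0$,
$$V_J(x)\ge c\theta^CV_{J'}(x),\quad V_J(y)\le C(1+d_J(x,y))^CV_J(x),\quad \int e^{-\delta d_J(x,\cdot)^2}dm_t\le C_\delta V_J(x). \tag{2.1}$$
Hence $\Gamma$ is continuous off the diagonal. Also, after changing $\Lambda$, the Gaussian bounds hold with $V_J(y)$ in place of $V_J(x)$.

For $t(w)>T_1$ let $W(w)=\int\Gamma(\zeta,w)\,dm_{T_1}(\zeta)$. This function is continuous, and
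$$W\asymp1,\qquad W(w)=\int W(\zeta)\Gamma(\zeta,w)\,dm_s(\zeta)\quad (T_1<s<t(w)). \tag{2.2}$$

The kernel defines a Markov process $Z_t=(X_t,t)$, $t(z)\le t\le T_2$, with law $\mathbb P_z$ when started at $z$. By (A1) and (A3), $\mathbb E_z\,d_I(X_t,X_{t'})^n\le C_n(|t-t'|/|I|)^{n/\Lambda}$ for all $n$. Kolmogorov's criterion therefore gives continuous paths. The process is Feller, hence strong Markov.

Let $\Omega$ be open and relatively compact in $\mathcal X\times(T_1,T_2)$, and let $E=S\setminus\Omega$. Define
$$\tau_\Omega=\inf\{t>t(z):Z_t\notin\Omega\},\qquad H_\varphi(z)=\mathbb E_z\,\varphi(Z_{\tau_\Omega})\quad(z\in\Omega).$$
Section 6 identifies $H_\varphi$ with the Perron solution in cases (I)–(IV).

Let $z_0=(o,0)\in\partial\Omega$. Put $\mathbb P=\mathbb P_{z_0}$, $T_0=\min(|T_1|,T_2)$, and
$$v(r)=V_{[0,r]}(o),\qquad Q(r)=\bar B_{[-r,r]}(o,1)\times[-r,r],\qquad\kappa(a)=\operatorname{cap}(E\cap\mathbf B(a)).$$
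The cylinders $Q(r)$ form a neighbourhood basis at $z_0$. By (A2) and (2.1),
$$c(r/R)^C\le v(r)/v(R)\le C(r/R)^c\qquad(r\le R). \tag{2.3}$$
By (A1), (2.3) and the upper Gaussian bound, the sets $\mathbf B(a)$ and $E_k$ are compact.

**Theorem 3.** *Under (A1)–(A3) the following are equivalent:*

1. *$z_0$ is regular;*
2. *$\sum_{k\ge1}\lambda^k\operatorname{cap}E_k=\infty$;*
3. *$\int_1^\infty\kappa(a)\,da=\infty$;*
4. *$\mathbb P(\tau_\Omega=0)=1$.*

*Moreover, for $0<r\le R\le T_0$ and $z\in\Omega\cap Q(r)$,*
$$|H_\varphi(z)-\varphi(z_0)|\le\sup_{\partial\Omega\cap Q(R)}|\varphi-\varphi(z_0)|+C(\operatorname{osc}\varphi)\exp\Big(-c\int_{1/v(R)}^{1/v(r)}\kappa(a)\,da\Big). \tag{2.4}$$

## 3. Three tools

**Lemma 4.** *For $z=(x,s)$ and $J=[s,t]$,*
$$\mathbb P_z\Big(\sup_{u\in J}d_J(x,X_u)\ge R\Big)\le Ce^{-cR^2}.$$

*Proof.* By (A1), (A3) and (2.1), $\mathbb P_{(y,u)}(d_J(y,X_t)\ge R/2)\le Ce^{-cR^2}$ for all $y$ and all $u\in J$. Let $\sigma$ be the first time at which $d_J(x,X_\sigma)\ge R$. If $\sigma\le t$, then $d_J(x,X_t)\ge R/2$ or $d_J(X_\sigma,X_t)\ge R/2$. Apply the preceding bound at time $s$ and, by the strong Markov property, at time $\sigma$. ∎

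The next lemma is a version of Nash's overlap argument [N].

**Lemma 5.** *Let $z=(x,s)$, $z'=(x',s')$, $s\le s'<t$ and $J=[s,t]$. Put $\varepsilon=(s'-s)/|J|+d_J(x,x')$. Then*
$$\int|\Gamma(z,\cdot)-\Gamma(z',\cdot)|\,dm_t\le C\varepsilon^c .$$

*Proof.* With $\theta$ and $R$ to be chosen, let $t_j=s+\theta^j|J|$, $J_j=[s,t_j]$ and $Q_j=\bar B_{J_j}(x,R)\times J_j$. Call a point *$j$-central* if its space coordinate lies in $\bar B_{J_j}(x,1)$ and its time lies in the first half of $J_j$.

From a $j$-central point, the density of $X_{t_j}$ is at least $c/V_{J_j}(x)$ on $B_{J_j}(x,1)$. So the laws of $Z_{t_j}$ from all such points have a common part of mass $c_0>0$, where $c_0$ is independent of $\theta$ and $R$.

Let $\sigma$ be the minimum of $t_j$ and the exit time of $X$ from $B_{J_j}(x,R)$. By Lemma 4, fix $R\ge\Lambda$ so that $\sigma<t_j$ has probability at most $c_0/4$ from every $j$-central point. The laws of $Z_\sigma$ from two such points are carried by $Q_j$ and have a common part of mass at least $c_0/2$. Now fix $\theta\le1/2$ with $\Lambda\theta^{1/\Lambda}R\le1$. Then every point of $Q_{j+1}$ is $j$-central.

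For a Borel set $F$, the function $u(\zeta)=\mathbb P_\zeta(X_t\in F)$ satisfies $u(\zeta)=\mathbb E_\zeta u(Z_\sigma)$. Thus
$$\operatorname{osc}_{Q_{j+1}}u\le(1-c_0/2)\operatorname{osc}_{Q_j}u .$$
By (A1), $z,z'\in Q_j$ whenever $\varepsilon\le\theta^{j\Lambda}$. The lemma follows. ∎

For compact $K\subset\mathcal X\times(T_1,T_2]$, put
$$u_K(z)=\mathbb P_z(Z_t\in K\text{ for some }t>t(z)).$$
Part (a) below uses Chung's last exit method [Ch].

**Lemma 6.**

*(a) There is a finite measure $\mu_K$ on $K$ with $u_K=\Gamma\mu_K$ everywhere.*

*(b) $\operatorname{cap}K\asymp\mu_K(K)\asymp\int u_K\,dm_{T_1}$.*

*(c) For $a>0$,*
$$\mathbb P\big(g(Z_s)<a\text{ and }Z_t\in K\text{ for some }0<s<t\big)\le Ca\operatorname{cap}K .$$

*Proof.* (a) Let $L=\sup\{t:Z_t\in K\}$, with $\sup\emptyset=-\infty$. Set
$$f_h(w)=h^{-1}\mathbb P_w(0<L-t(w)\le h),\qquad \mu_h=f_h\,m.$$
Let $\phi$ be bounded, and continuous for $t>T_1$. The Markov property gives, as $h\downarrow0$,
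$$\int\Gamma(z,\cdot)\phi\,d\mu_h=\mathbb E_z\,\frac1h\int_{t(z)}^{T_2}\phi(Z_t)\mathbf 1_{\{t<L\le t+h\}}\,dt\ \longrightarrow\ \mathbb E_z[\phi(Z_L);L>t(z)]. \tag{3.1}$$
These quantities are bounded by $\|\phi\|_\infty u_K(z)$, and $u_K$ is $m_{T_1}$-integrable by Lemma 4.

Replace $\phi$ by $\phi/W$ and integrate in $dm_{T_1}(z)$. This shows that $\mu_h$ converges, against bounded continuous functions, to the finite measure $\mu_K$ on $K$ given by
$$\int\phi\,d\mu_K=\int\mathbb E_z[(\phi/W)(Z_L);L>T_1]\,dm_{T_1}(z). \tag{3.2}$$
If $\phi\in C_c(S\setminus\{z\})$, then $\Gamma(z,\cdot)\phi$ is bounded and continuous. So the limit in (3.1) equals $\int\Gamma(z,\cdot)\phi\,d\mu_K$. Letting $\phi\uparrow\mathbf 1_{S\setminus\{z\}}$ proves (a).

(b) By (3.2) and (a), $\int u_K\,dm_{T_1}\asymp\mu_K(K)\le\operatorname{cap}K$.

Conversely, let $\mu$ be carried by $K$ with $\Gamma\mu\le1$, and let $t(z)=T_1$. Let $F\subset\{t>T_1\}$ be a compact neighbourhood of $K$, with entrance time $\sigma$. The strong Markov property gives
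$$\Gamma(z,w)=\mathbb E_z[\Gamma(Z_\sigma,w);\sigma<\infty]$$
for $m$-a.e. $w\in\operatorname{int}F$. Since $Z_\sigma\in\partial F$, both sides are continuous on $\operatorname{int}F$, so equality holds everywhere there. Hence $\Gamma\mu(z)\le u_F(z)$. Letting $F\downarrow K$ gives $\Gamma\mu(z)\le u_K(z)$. Integrating in $z$ yields $\int W\,d\mu\le\int u_K\,dm_{T_1}$.

(c) Fix times $0<t_1<\dots<t_n$. Let $\rho_j$ be the $m_{t_j}$-density of $Z_{t_j}$ on the event that $g(Z_{t_i})<a$ for some $i\le j$. Then $\rho_j=g<a$ on $\{g<a\}$. Elsewhere
$$\rho_j=\int\rho_{j-1}(\zeta)\Gamma(\zeta,\cdot)\,dm_{t_{j-1}}(\zeta),$$
read as $0$ for $j=1$. By (2.2) and induction, $\rho_j\le aW/\inf W$ for all $j$.

Let $\sigma=\inf\{s>0:g(Z_s)<a\}$. Refining the set of times and using continuity of paths, we find that the density of $Z_t$ on $\{\sigma<t\}$ is at most $Ca$. By Fatou's lemma and the Markov property,
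$$\mathbb P(\sigma<L)\le\liminf_{h\to0}\int_0^{T_2}\mathbb E[f_h(Z_t);\sigma<t]\,dt\le Ca\lim_{h\to0}\mu_h(S)=Ca\,\mu_K(K).\qquad∎$$

Since $\Gamma(\cdot,z_0)$ is unbounded and $\Gamma\mu_K\le1$, the measure $\mu_K$ has no atom at $z_0$. Thus (a) and (b) give
$$p_k:=u_{E_k}(z_0)\asymp\lambda^k\operatorname{cap}E_k,\qquad\operatorname{cap}\mathbf B(a)\le C/a. \tag{3.3}$$
The function $u_K$ is subadditive in $K$. So for $k\le n$, part (b) also gives
$$c\lambda^{-k}p_k\le\kappa(\lambda^k)\le C\sum_{j=k}^n\lambda^{-j}p_j+C\lambda^{-n}.$$
As $\kappa$ is nonincreasing, summation yields
$$c\sum_{k=l}^np_k-C\le\int_{\lambda^l}^{\lambda^n}\kappa(a)\,da\le C\sum_{k=l}^np_k+C. \tag{3.4}$$
In particular, conditions 2 and 3 of Theorem 3 are both equivalent to $\sum p_k=\infty$.

## 4. Crossing the level sets of the fundamental solution

Put $\tilde\Gamma(z,w)=\Gamma(z,w)/W(w)$, $\tilde m_t=Wm_t$ and $\tilde g=g/W$. By (2.2), $\tilde\Gamma$ has integral $1$ in each variable with respect to the measures $\tilde m_t$. Its transpose, with time reversed, therefore satisfies (A1)–(A3) on $[0,T_2]$, with a constant depending only on $\Lambda$. We call it the *dual kernel*. Lemma 5 applies to it.

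**Lemma 7 (Harnack inequality with a gain).** *Let $M\ge1$, $z=(x,s)$ and $w=(y,s+\tau)$, where $0<\tau\le Ms$. Put $J=[s,s+\tau]$ and $D=d_J(x,y)$. Let $z'=(x',s')$ with $s'\in J$, and put $\varepsilon=(s'-s)/\tau+d_J(x,x')$. Then, with constants depending also on $M$,*
$$\tilde g(z)\le Ce^{CD^2}\tilde g(w), \tag{4.1}$$
$$\tilde g(z)-\tilde g(z')\le C\varepsilon^ce^{CD^2}\tilde g(w). \tag{4.2}$$

*Proof.* Fix $0<\eta\le1/(2M)$ with $4\Lambda^4\eta^{2/\Lambda}\le1$. Let $s_1=s-\eta\tau>0$, $J_1=[s_1,s]$ and $J_2=[s_1,s+\tau]$. For $\zeta=(\xi,s_1)$ put
$$G(\zeta)=V_{J_1}(\xi)^{-1}\exp\big(-d_{J_1}(\xi,x)^2/(2\Lambda)\big).$$
By (A1) and the choice of $\eta$,
$$\Lambda d_{J_2}(\xi,y)^2\le d_{J_1}(\xi,x)^2/(2\Lambda)+2\Lambda^3D^2.$$
Also $V_{J_2}(\xi)\le CV_{J_1}(\xi)$. The Gaussian bounds therefore give
$$\tilde\Gamma(\zeta,z)\le CG(\zeta),\qquad G(\zeta)\le Ce^{CD^2}\tilde\Gamma(\zeta,w). \tag{4.3}$$

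Let $s_2=s-\eta\tau/2$. By (A1), $d_{[s_2,s']}\le Cd_{J_2}\le Cd_J$. The reproduction formula at time $s_2$ and Lemma 5 for the dual kernel give
$$|\tilde\Gamma(\zeta,z)-\tilde\Gamma(\zeta,z')|\le\frac C{V_{J_1}(\xi)}\int|\tilde\Gamma(\cdot,z)-\tilde\Gamma(\cdot,z')|\,d\tilde m_{s_2}\le\frac{C\varepsilon^c}{V_{J_1}(\xi)} .$$
The positive part of this difference is also at most $\tilde\Gamma(\zeta,z)\le CV_{J_1}(\xi)^{-1}e^{-d_{J_1}(\xi,x)^2/\Lambda}$. Taking the geometric mean of the two bounds,
$$\tilde\Gamma(\zeta,z)-\tilde\Gamma(\zeta,z')\le C\varepsilon^{c/2}G(\zeta). \tag{4.4}$$
Multiply (4.3) and (4.4) by $\tilde g(\zeta)$ and integrate in $d\tilde m_{s_1}$. The reproduction formula gives (4.1) and (4.2). ∎

Let $k_0$ be the least integer with $\lambda^{-k_0}\le v(T_0)$. For $k\ge k_0$ put
$$r_k=\sup\{r\in(0,T_0]:v(r)\le\lambda^{-k}\}.$$
This sequence is nonincreasing. By (2.3),
$$v(r_k)\asymp\lambda^{-k},\qquad r_k/r_l\le Ce^{-c(k-l)}\quad(k\ge l\ge k_0). \tag{4.5}$$
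By the upper Gaussian bound, every $(x,s)\in\mathbf B(\lambda^k)\setminus\{z_0\}$ satisfies
$$0<s\le Cr_k,\qquad d_{[0,s]}(o,x)^2\le C+C\log^+(r_k/s). \tag{4.6}$$

**Proposition 8.** *There is $\gamma>0$, depending only on $\Lambda$ and $\lambda$, such that for all $k\ge k_0$, $z\in\mathbf B(\lambda^k)$ and $b\ge0$,*
$$\mathbb P_z\big(g(Z_t)\le e^{-b}\lambda^k\text{ for some }t\in I\text{ with }t(z)<t\le e^{\gamma b}r_k\big)\le Ce^{-cb}.$$

*Proof.* We may assume that $b$ is large and $t(z)<T_2$. Write $z=(x,s)$ and $r=r_k$. Call $w=(y,t)$ *bad* if $s<t\le e^{\gamma b}r$ and $g(w)\le e^{-b}\lambda^k$. For such $w$ put $\tau=t-s$ and $D=d_{[s,t]}(x,y)$.

We will find $\rho>0$, depending on $z$ but not on $w$, such that every bad point satisfies
$$D^2\ge c\big(b+\psi(\tau)\big)-C,\qquad\text{where }\ \psi(\tau)=\min\{|\log(\tau/r)|,\ |\log(\tau/\rho)|\}. \tag{4.7}$$

*Long lags: $\tau>Ms$, with $M\ge1$ to be chosen.* By (A1) and (4.6),
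$$d_{[0,t]}(o,x)^2\le C\Big(\frac st\Big)^{2/\Lambda}\Big(1+\log\frac ts+\log^+\frac rt\Big)\le C+CM^{-2/\Lambda}\log^+\frac rt .$$
If $z=z_0$, the left side is zero and the final bound is trivial. The lower Gaussian bound at $w$ gives
$$\Lambda d_{[0,t]}(o,y)^2\ge b+\log\big(v(r)/v(t)\big)-C.$$
By the triangle inequality and (A1),
$$2\Lambda^3D^2\ge b+\log\frac{v(r)}{v(t)}-CM^{-2/\Lambda}\log^+\frac rt-C,$$
with $C$ independent of $M$.

If $t\le r$, then $\log(v(r)/v(t))\ge c\log(r/t)-C$. Fix $M$ so large that the term containing $M$ takes away at most half of $c\log(r/t)$.

If $r<t\le e^{\gamma b}r$, then
$$\log\big(v(r)/v(t)\big)\ge-C\log(t/r)-C\ge\log(t/r)-(C+1)\gamma b-C.$$
Fix $\gamma$ with $(C+1)\gamma\le1/2$.

Since $\tau\le t\le2\tau$, in both cases $D^2\ge c(b+|\log(\tau/r)|)-C$. If $z=z_0$, every lag is long and we take $\rho=r$.

*Short lags: $\tau\le Ms$.* Since $g(z)\ge\lambda^k$ and $b$ is large,
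$$\tilde g(w)\le Ce^{-b}\tilde g(z)\le\tilde g(z)/2.$$
So (4.1) gives
$$D^2\ge cb-C. \tag{4.8}$$

For $0<u\le T_2-s$ let $\mathcal C_u=\bar B_{[s,s+u]}(x,1)\times[s,s+u]$. Let $\rho$ be the infimum of those $u$ for which $\mathcal C_u$ contains a point with $\tilde g\le\tilde g(z)/2$. If there is no such $u$, let $\rho=T_2-s$. By continuity of $\tilde g$, $\rho>0$. There are three cases.

- If $\tau\le\rho/2$, then $w\notin\mathcal C_{\rho/2}$. Hence $1<d_{[s,s+\rho/2]}(x,y)\le\Lambda(2\tau/\rho)^{1/\Lambda}D$, and so $D^2\ge c\log(\rho/\tau)$. Average this with (4.8).

- If $\rho/2<\tau<2\rho$, then (4.8) suffices.

- If $\tau\ge2\rho$, choose $u\le2\rho$ and $z'\in\mathcal C_u$ with $\tilde g(z')\le\tilde g(z)/2$. In Lemma 7 we then have $\varepsilon\le C(\rho/\tau)^{1/\Lambda}$. So (4.2) gives
$$\tfrac12\tilde g(z)\le C(\rho/\tau)^ce^{CD^2}e^{-b}\tilde g(z).$$

In each case $D^2\ge c(b+|\log(\tau/\rho)|)-C$. This proves (4.7).

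*Summation.* Let $\tau_j=2^{-j}(T_2-s)$. By (A1) and (4.7), a bad point with $\tau_{j+1}\le\tau\le\tau_j$ satisfies
$$d_{[s,s+\tau_j]}(x,y)^2\ge c(b+\psi(\tau_j))-C.$$
By Lemma 4, the probability of meeting a bad point is at most
$$Ce^{-cb}\sum_{j\ge0}e^{-c\psi(\tau_j)}\le Ce^{-cb},$$
uniformly in $r$ and $\rho$. ∎

A related dyadic summation is used in [JKL, §3.1] for level sets of an explicit Gaussian, where the shape of the boundary supplies the gain.

## 5. Proof of Theorem 3

Apply Proposition 8 with $z=z_0$, keeping $e^{-b}\lambda^k$ fixed and letting $k\to\infty$. This gives
$$g(Z_t)\to\infty\quad\text{as }t\downarrow0,\qquad\mathbb P\text{-a.s.} \tag{5.1}$$
So the hitting times $\sigma_k=\inf\{t>0:Z_t\in E_k\}$ are $\mathbb P$-a.s. positive, and $p_k=\mathbb P(\sigma_k<\infty)$.

**Step 1: correlations.** We claim that for $k>l\ge k_0$,
$$\mathbb P(\sigma_k<\infty,\ \sigma_l<\infty)\le p_kp_l+Ce^{-c(k-l)}p_k. \tag{5.2}$$
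We may assume that $k-l$ is large. Then $E_k\cap E_l=\{z_0\}$, so the two hitting times differ when they are finite. By Lemma 6(c) and (3.3),
$$\mathbb P(\sigma_l<\sigma_k<\infty)\le C\lambda^{l+2}\operatorname{cap}E_k\le C\lambda^{l-k}p_k .$$

For the opposite order, the strong Markov property reduces the claim to
$$u_{E_l}(z)\le p_l+Ce^{-c(k-l)}\qquad\text{for }z=(x,s)\in E_k\setminus\{z_0\}.$$
Let $b=(k-l-1)\log\lambda$ and $T=e^{\gamma b}r_k$. By Proposition 8, the $\mathbb P_z$-probability of hitting $E_l$ by time $T$ is at most $Ce^{-cb}$. If $T\ge T_2$ we are done.

Otherwise (4.6) and (A1) give $s<T$ and
$$\frac sT+d_{[0,T]}(o,x)\le C\Big(\frac sT\Big)^{1/\Lambda}\Big(1+\log^+\frac{r_k}s\Big)^{1/2}\le C\Big(\frac{r_k}T\Big)^{1/\Lambda}\le Ce^{-cb}.$$
By Lemma 5, the probability of hitting $E_l$ after time $T$ is
$$\mathbb E_zu_{E_l}(Z_T)\le\mathbb E\,u_{E_l}(Z_T)+Ce^{-cb}\le p_l+Ce^{-cb}.$$
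This proves (5.2).

By (5.2), the variance of $\sum_{k=l}^n\mathbf 1_{\{\sigma_k<\infty\}}$ is at most $C\sum_{k=l}^np_k$. Chebyshev's inequality gives
$$\mathbb P(\sigma_k=\infty\text{ for all }l\le k\le n)\le C\Big(\sum_{k=l}^np_k\Big)^{-1}. \tag{5.3}$$
If $\sum p_k=\infty$, then almost surely infinitely many $E_k$ are hit. By (4.6), condition 4 holds.

**Step 2: a convergent series implies irregularity.** Suppose $\sum p_k<\infty$. Almost surely only finitely many $E_k$ are hit. By (5.1), $\tau_\Omega>0$ a.s., so condition 4 fails. For $\varphi(x,t)=|t|$, the Markov property gives
$$\mathbb E[\tau_\Omega;\tau_\Omega>t]=\mathbb E[H_\varphi(Z_t);\tau_\Omega>t].$$
As $t\downarrow0$, the left side tends to $\mathbb E\tau_\Omega>0$. If $z_0$ were regular, the right side would tend to $0$. So $z_0$ is irregular.

**Step 3: the boundary estimate.** It remains to prove (2.4), which shows that condition 3 implies condition 1. We group the series into blocks; compare the packing arguments in [K] and [JKL].

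Let $Q^\circ(r)=B_{[-r,r]}(o,1)\times(-r,r)$. We claim that there is an integer $q$, depending only on $\Lambda$ and $\lambda$, with the following property. If $n\ge k_0$ and
$$\sum_{k=n+2q}^{n'-2q}p_k\ge q, \tag{5.4}$$
then $Q(r_{n'})\subset Q^\circ(r_n)$, and
$$\mathbb P_z\big(Z\text{ hits }E\text{ before leaving }Q^\circ(r_n)\big)\ge\tfrac12\qquad\text{for all }z\in Q(r_{n'}). \tag{5.5}$$

The inclusion follows from (A1) and (4.5). To prove (5.5), let $o(1)$ denote quantities that tend to zero as $q\to\infty$, at a rate depending only on $\Lambda$ and $\lambda$.

By (5.3), with $\mathbb P$-probability $1-o(1)$ the path hits some $E_k$ with $n+2q\le k\le n'-2q$. By (4.5) and (4.6), these sets lie in $\{t\le r_{n+q}\}$. Apply Proposition 8 at $z_0$, with index $n'-q$ and $b=(q-1)\log\lambda$. It shows that with probability $1-o(1)$ none of these sets is hit by time $r_{n'-q}$. Thus
$$\mathbb P\big(Z_t\in E\text{ for some }t\in[r_{n'-q},r_{n+q}]\big)=1-o(1).$$
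By Lemma 5 at time $r_{n'-q}$, the same holds under $\mathbb P_z$ for every $z\in Q(r_{n'})$. By Lemma 4, (A1) and (4.5), the $\mathbb P_z$-probability of leaving $Q^\circ(r_n)$ by time $r_{n+q}$ is $o(1)$. This proves (5.5) for large $q$, which we now fix.

Since $\kappa(a)\le C/a$, estimate (2.4) is trivial unless $r/R$ is small. In that case choose integers $k_0\le l\le n$ such that
$$\lambda^l\asymp\frac1{v(R)},\qquad\lambda^n\asymp\frac1{v(r)},\qquad Q(r_l)\subset Q(R),\qquad Q(r)\subset Q(r_k)\quad(l\le k\le n).$$
Put $n_0=l$. Let $n_{i+1}$ be the least integer for which the pair $(n_i,n_{i+1})$ satisfies (5.4), continuing as long as this integer exists and is at most $n$. Let $n_j$ be the last one obtained. Since $p_k\le1$,
$$\sum_{k=l}^np_k\le(j+1)(5q+1).$$

Apply (5.5) successively, using the strong Markov property at the exit times from $Q^\circ(r_{n_{j-1}}),\dots,Q^\circ(r_{n_0})$. For $z\in\Omega\cap Q(r)$ this gives
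$$\mathbb P_z(Z_{\tau_\Omega}\notin Q(R))\le2^{-j}\le C\exp\Big(-c\sum_{k=l}^np_k\Big).$$
Together with (3.4) and $\kappa(a)\le C/a$, this proves (2.4). ∎

## 6. Proof of Theorem 1

Translate and reverse time, and restrict to a compact time interval whose interior contains the time projection of $\overline\Omega$. By mass conservation and the reproduction formula, this restriction does not change the capacity of small compact sets near $z_0$.

### The hypotheses (A1)–(A3)

**Classes (I) and (II).** Take $d_J(x,y)=|x-y|/\sqrt{|J|}$ and Lebesgue measure. Then (A1) and (A2) are clear. Property (A3) is due to Aronson [A] for (I) and to Dong–Escauriaza–Kim [DEK] for (II); see also [JKL, §1].

Lanconelli [L75] proved that the capacities of the kernels $t^{-N/2}e^{-\beta|x|^2/t}$, $\beta>0$, are all comparable to thermal capacity; see [JKL, §1.2]. By the Gaussian bounds, so is $\operatorname{cap}$.

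**Class (III).** Take $d_J=d/\sqrt{|J|}$ and Lebesgue measure. Doubling is assumed in [TU]. The reverse doubling in (A2) holds in every connected unbounded doubling space. The reproduction formula is [TU, Proposition 2.3].

Only mass conservation remains. In the original time direction, let
$$u(x,t)=\int\Gamma(x,t,\xi,\tau)\,d\xi,\qquad U(x,t)=\int\Gamma(x,t,\xi,\tau)\,d(\xi,0)\,d\xi .$$
Both are nonnegative solutions for $t>\tau$. The function $u$ is bounded and has initial value $1$ [TU, Remark 2.2]. The lower Gaussian bound gives $U\ge c\,(d(x,0)-\sqrt{t-\tau})$. The weak maximum principle on large cylinders yields $|u-1|\le\delta U$ for every $\delta>0$. Thus $u=1$.

**Class (IV).** The fundamental solution is constructed in [DP]. By [LPP, Theorem 1.3], on bounded time intervals it lies between multiples of the kernels of two such operators with constant scalar $A$.

Use the coordinates $y=e^{-tB}x$, let $m_t$ be the image of Lebesgue measure, and put
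$$d_J(y,y')=|\mathsf C_J^{-1/2}(y-y')|,\qquad \mathsf C_J=\int_Je^{-uB}\sigma\sigma^Te^{-uB^T}du .$$
The bounds of [LPP] then take the form (A3).

Let $\mathsf D_r=\operatorname{diag}(r^{1/2},r^{3/2},\dots)$ be the block dilations in a Kalman basis. The standard scaling estimates ([LP]; also [G, §2]) state that $\mathsf C_{[0,r]}\asymp\mathsf D_r^2$ and that $\mathsf D_r^{-1}e^{uB}\mathsf D_r$ is bounded for $|u|\le r\le|I|$. Hence
$$d_J(y,y')\asymp|\mathsf D_{|J|}^{-1}e^{uB}(y-y')|\qquad\text{for every }u\in J.$$
This gives (A1) and (A2).

### Identification with the Perron solution

We recall the standard argument. In each class, superparabolic functions are defined by comparison with solutions on a basis of sets for which the Dirichlet problem is solvable. These are cylinders in (I) and (II), and regular sets in (III) and (IV). By Wiener's resolutivity theorem, the upper and lower Perron solutions agree for continuous data (see [CC], and also [L75], [LU]).

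First, if $u$ is a solution near $\overline U$, then
$$u(z)=\mathbb E_zu(Z_{\tau_U})\qquad(z\in U). \tag{6.1}$$
Indeed, by the strong Markov property, (6.1) holds for potentials $\Gamma f(z)=\mathbb E_z\int f(Z_t)\,dt$ with $f$ bounded and zero near $\overline U$. Let $\chi$ be a cutoff equal to $1$ near $\overline U$, and let $f_j$ be mollifications of $-\mathcal H(\chi u)$. Then $\Gamma f_j\to u$ uniformly on $\overline U$:

- in (III) and (IV), because $f_j$ converges uniformly;
- in (II), because $f_j$ converges in $L^{N+1}$ and $\Gamma$ maps $L^{N+1}$ boundedly to $L^\infty$;
- in (I), because $f_j$ converges in $L^2_tH^{-1}_x$, so the energy estimate and Moser's local bound apply.

This proves (6.1). By exhaustion and lower semicontinuity, every superparabolic $u$ in $\Omega$ satisfies $u(z)\ge\mathbb E_zu(Z_{\tau_U})$ for each basis set $U\Subset\Omega$.

Let $u$ belong to the upper Perron class of $\varphi$, and cover a compact $K\subset\Omega$ by finitely many basis sets. Iterate their exit times, each time choosing a set that contains a ball of fixed radius around the current point. By continuity of paths, after finitely many steps we reach a stopping time $\sigma<\tau_\Omega$ with $Z_\sigma\notin K$. Fatou's lemma gives $u(z)\ge\mathbb E_zu(Z_\sigma)$. Letting $K\uparrow\Omega$ gives $u(z)\ge\mathbb E_z\varphi(Z_{\tau_\Omega})$.

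The reverse inequality holds for the lower class. So $H_\varphi$ is the Perron solution, and Theorem 1 follows from Theorem 3. ∎

## 7. Proof of Theorem 2

### Part (a)

Subtracting a constant antisymmetric matrix does not change the operator. After a linear change of variables we may therefore assume $A_0=\mathrm{Id}$. Let $\Gamma_0$ and $g_0$ refer to the heat equation.

*Step 1: a global comparison.* Suppose first that $|A-\mathrm{Id}|\le\varepsilon\le1$ everywhere. We claim that $\Gamma\asymp\Gamma_0$ at pairs of points with time lag $\tau$ and $\varepsilon|x-y|^2/\tau\le K$. The constants depend only on $K$, $N$ and the ellipticity.

Use the original time direction. By translation and scaling it suffices to estimate $u(2\xi,1)$, where $u$ is the fundamental solution with pole at the origin and $4\varepsilon|\xi|^2\le K$. Write
$$u(x,t)=e^{-\xi\cdot x+|\xi|^2t}\,U(x-2t\xi,t),\qquad F(y,t)=A(y+2t\xi,t)-\mathrm{Id}.$$
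Then $U$ is the fundamental solution of
$$\partial_tU=\operatorname{div}\big((\mathrm{Id}+F)\nabla U-UF\xi\big)-\xi\cdot F\nabla U+(\xi\cdot F\xi)\,U .$$
The lower order coefficients are bounded by $\sqrt K+K$. Aronson's two-sided bounds [A] allow bounded lower order terms, and give $U(0,1)\asymp1$. Thus $u(2\xi,1)\asymp e^{-|\xi|^2}$, as claimed.

*Step 2: localization.* Return to reversed time and to the hypothesis of (a). For fixed $M$ and small $t_*$, we claim that $g\asymp g_0$ on
$$P=\{(y,t):\ 0<t\le t_*,\ |y|^2\le Mt\log\log(1/t)\}.$$
Given $w=(y,t)\in P$, let $A'=A$ on $\{(x,s):|x|<t^{1/4},\ |s|<t^{1/2}\}$ and $A'=\mathrm{Id}$ elsewhere. Let $\Gamma'$ be the corresponding kernel. Since $\omega(t^{1/4})\log\log(1/t)$ is bounded, Step 1 gives $\Gamma'(z_0,w)\asymp g_0(w)$.

In this cylinder the singularities of $\Gamma(\cdot,w)$ and $\Gamma'(\cdot,w)$ cancel. Their difference is a solution that vanishes for times $s>t$. On the lateral boundary it is bounded by $Ct^{-N/2}e^{-c/\sqrt t}$. By the maximum principle the same bound holds at $z_0$. This error is negligible compared with
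$$g_0(w)\ge ct^{-N/2}(\log(1/t))^{-M/4},$$
and the claim follows.

*Step 3: conclusion.* Fix $M$ large. By Lemma 4 at dyadic times and the Borel–Cantelli lemma, both diffusions almost surely stay in $P$ for all sufficiently small $t>0$. By condition 4 of Theorem 3, replacing $E$ near $z_0$ by $E\cap\overline P$ changes regularity for neither operator.

On $P$ we have $g\asymp g_0$, and both capacities are comparable to thermal capacity. So the two integrals in condition 3 diverge together.

### Part (b)

We may assume $\omega\le1$. Take $A=(1+\omega(\sqrt{|t|}))\,\mathrm{Id}$. Then
$$g(y,t)=g_0(y,\vartheta(t)),\qquad\vartheta(t)=\int_0^t(1+\omega(\sqrt s))\,ds .$$
Let $t_j=e^{-j^2}$ and $\omega_j=\omega(\sqrt{t_j/2})$. Then $1+\omega_j/2\le\vartheta(t_j)/t_j\le2$. On the annulus $t_j\log j\le|y|^2\le2t_j\log j$ it follows that
$$g(y,t_j)\ge2^{-N/2}e^{\omega_j(\log j)/12}\,g_0(y,t_j).$$
The $g_0(\cdot,t_j)$-mass of this annulus is $j^{-1/4+o(1)}$, which exceeds $1/j$ for large $j$.

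Since $\omega$ is monotone and $\omega(r)\log\log(1/r)$ is unbounded, we can choose large integers $n_i$, $i\ge1$, with
$$n_{i+1}>2n_i,\qquad\omega_{2n_i}\log n_i\ge i^2.$$
For $n_i<j\le2n_i$, let $D_j$ be a closed subannulus of $g_0(\cdot,t_j)$-mass $2^{-i}/n_i$. Let $\Omega$ be an open ball about $z_0$ with $z_0$ and all the sets $D_j\times\{t_j\}$ removed.

For the heat equation,
$$\sum_j\mathbb P(X_{t_j}\in D_j)=\sum_i2^{-i}<\infty.$$
So condition 4 fails and $z_0$ is irregular.

For $A$, the same sum is at least $2^{-N/2}\sum_i2^{-i}e^{i^2/12}=\infty$. On $D_j\times\{t_j\}$ we have $\log g=Nj^2/2+O(\log j)$, so each $E_k$ with $k$ large meets at most one of these sets. Hence $\sum p_k=\infty$ and $z_0$ is regular. ∎

## 8. A Petrovskii test for every operator

For domains defined through $g$, the capacity can be computed.

**Corollary 9.** *Assume (A1)–(A3) and let $0<t_*<T_2$. Let $h$ be positive, continuous and strictly decreasing on $(0,t_*]$, with $h(0+)=\infty$. Suppose $z_0$ lies on the boundary of*
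$$\Omega=\{(y,t):0<t<t_*,\ g(y,t)>h(t)\}.$$
*Then $z_0$ is regular if and only if*
$$\int_0^{t_*}\Big(\int_{\mathcal X}\min\{g(y,t),h(t)\}\,dm_t(y)\Big)\frac{|dh(t)|}{h(t)}=\infty .$$

*Proof.* Let $a=h(s)$ be large. The set $K=E\cap\mathbf B(a)$ lies in $\{0\le t\le s\}$ and contains $\{g=a,\ t\le s\}$.

Consider the process of the dual kernel, started at a point $w$ with $t(w)=s$ and run down to time $0$. By the reproduction formula, $\tilde g$ is a continuous positive martingale along it for $t>0$. This martingale tends to $0$ almost surely, because $m_0(\{o\})=0$. By optional stopping, it reaches $[a',\infty)$ with probability $\min(1,\tilde g(w)/a')$.

By continuity, the dual path almost surely meets $K$ exactly when $\sup g\ge a$ along it. Since $W\asymp1$, this has probability comparable to $\min(1,g(w)/a)$.

Under $\int\mathbb P_z\,dm_{T_1}(z)$, the point $Z_s$ has distribution $\tilde m_s$ and the reversed path is the dual process. Lemma 6(b) therefore gives
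$$\kappa(a)\asymp\frac1a\int\min(g,a)\,dm_s .$$
Now apply condition 3 of Theorem 3. ∎

For example, on a Carnot group of homogeneous dimension $\mathsf Q$, suppose $g\ge c_0t^{-\mathsf Q/2}e^{-b_0d^2/t}$. Take $h(t)=c_0t^{-\mathsf Q/2}/\log(1/t)$. The integral dominates a multiple of $\int_0 dt/(t\log(1/t))$, so it diverges. By monotonicity of the criterion in $E$, the vertex of
$$\{d^2<Ct\log\log(1/t)\}$$
is regular for all $C\le1/b_0$. The range obtained in [TU, Corollary 4.4] is $C<\mathsf Q/((\mathsf Q+4)b_0)$. The constant $1/b_0$ is optimal already for the heat equation [P].
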